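\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath,mathrsfs,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\newcommand{\dd}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\cD}{\mathscr D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\sP}{\mathsf P}
\newcommand{\fl}{\mathrm d}
\newcommand{\be}{\bar\eta}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Invariance principle out of equilibrium]{Speed-change exclusion as a random
environment: invariance principle out of equilibrium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an invariance principle for a slowed-down random walk driven by a
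one-dimensional speed-change exclusion process that starts from a smooth,
non-constant density profile. We assume no gradient condition, no monotonicity
and no smallness. The fluctuations of the walker solve a linear equation forced
by a Brownian motion and by the values, along the limiting trajectory, of the
non-equilibrium fluctuation field of the environment. The main step is a
Boltzmann--Gibbs principle that holds out of equilibrium at a single site, which
may be chosen by the walker.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this article is the slowed-down random walk in dynamical random
environment introduced in \cite{AFJV}. Its law of large numbers \cite{AFJV} and
its large deviations principle \cite{AJV} allow the environment to start from a
non-constant density profile. The central limit theorem was obtained by Jara and
Menezes \cite{JM1}, for general speed-change exclusion processes, but only in
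equilibrium. We prove it out of equilibrium.

The model is defined in Section \ref{s2}. The reader may think of a walker that
prefers to step right when it stands on a particle and left when it stands on a
hole, while the particles spread from an uneven initial profile. To first order,
the walker follows a curve $\gamma$ determined by the hydrodynamic equation. We
show that its displacement from $\gamma$ has two independent sources: its own
steps, and the density fluctuations that it meets along $\gamma$. Both are
amplified or damped by the slope of the profile.

The problem belongs to two areas. The first is that of random walks in slowly
mixing environments. When the walker is not slowed down, limit theorems for
one-dimensional simple exclusion in equilibrium are proved in \cite{HKT,CKR},
away from a critical density and by monotone couplings. Such couplings are not
available for speed-change processes. For the slowed-down walker, \cite{JM1}
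identifies a non-Brownian contribution of the environment with the limit of
occupation times found by Gon\c calves and Jara \cite{GJ}. Occupation times out of
equilibrium are treated in \cite{EFX} for simple exclusion, where duality holds.
Additive functionals of non-gradient processes are studied in \cite{GYZ}.

The second area is the fluctuation theory of hydrodynamic limits. The proof in
\cite{JM1} takes the equilibrium fluctuations of the environment as an input. Out
of equilibrium, density fluctuations have been derived for gradient systems by
Chang and Yau \cite{CY}, Jara and Menezes \cite{JM2}, and Landim and Sethuraman
\cite{LS}. The last paper lists the non-gradient case as open. For non-gradient
exclusion, the hydrodynamic limit is due to Funaki, Uchiyama and Yau \cite{FUY},
following Varadhan \cite{V}. Funaki, Gu and Wang \cite{FGW} obtained a rate
$n^{-\kappa}$ with a small $\kappa$. Fluctuations live at scale $n^{-1/2}$, so we
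cannot quote the input we need, and we prove it along the way.

That input is still not enough. The walker does not see averages of the
environment. It sees one site, which it selects according to the environment
itself. Our main estimate, Theorem \ref{single}, linearizes a local function at
one prescribed site, under an arbitrary law. Its cost is no larger than the cost
we pay for the sum over all $n$ sites. Since the law is arbitrary, we can apply it
conditionally on the position of the walker.

The proof has three parts. In Section \ref{s3} we improve the small exponent of
\cite{FGW} by an iteration over scales. The scheme is borrowed from elliptic
homogenization \cite{AL,AKM}, and a related two-scale expansion for exclusion
appears in \cite{GY}. In Section \ref{s4} we run Yau's relative entropy method
\cite{Y} with a corrected reference measure, as in \cite{FUY}, but with a
corrector of mesoscopic range. The replacement of the two outer factors of a
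product by averages comes from \cite{JM1,JM2}. We combine it with a Sobolev-type
inequality that converts a global entropy bound into a bound at one site. In
Sections \ref{s5}--\ref{s7} we compute the additive functional of the walker by
solving a backward equation with a moving point source.

We work with a periodic environment, while \cite{JM1} works on $\bb Z$. The
entropy exponent $9/20$ below is not meant to be optimal. We say nothing about the
walker that is not slowed down.

\section{Notation and results}\label{s2}

\subsection{A warm-up example}

Put particles on a ring of $n$ sites, and exchange the occupation variables at $x$
and $x+1$ at rate $n^2(1+a\,\eta_{x-1}\eta_{x+2})$, with $a>-1$. For $a\ne0$ this
process is not of gradient type. On a particle, the walker jumps right at rate
$n\alpha$ and left at rate $n\beta$. On a hole the rates are reversed. Let
$u$ be the hydrodynamic density and $X$ the limiting fluctuation field. The walker
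follows the solution of $\dot\gamma=(\alpha-\beta)(2u(t,\gamma)-1)$. We will prove
that $(x^n_t-n\gamma_t)/\sqrt n$ converges to the solution of
\[
dY_t=2(\alpha-\beta)\big\{\partial_xu(t,\gamma_t)\,Y_t+X_t(\gamma_t)\big\}\,dt
+\sqrt{\alpha+\beta}\,dB_t .
\]
The field $X_t$ is only a distribution, but $\int_0^tX_s(\gamma_s)\,ds$ makes sense.

\subsection{General setting}

Let $\Omega=\{0,1\}^{\bb Z}$, with shifts $\tau_x$ and Bernoulli measures
$\nu_\rho$. We write $\wt g(\rho)=\int g\,d\nu_\rho$, $\chi=\rho(1-\rho)$,
$\nabla_xf(\eta)=f(\eta^{x,x+1})-f(\eta)$ and $\zeta_x=\eta_x-\eta_{x+1}$. Let
$c:\Omega\to\bb R$ satisfy
\begin{itemize}
\item[i)] \emph{Finite range:} $c$ is local;
\item[ii)] \emph{Ellipticity:} $c\ge\epsilon_0>0$;
\item[iii)] \emph{Reversibility:} $c$ does not depend on $\eta_0,\eta_1$.
\end{itemize}
Set $c_x=\tau_xc$ and $L=\sum_xc_x\nabla_x$. The mobility $\sigma$ and the
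diffusion coefficient $D$ are
\begin{equation}\label{sigma}
\sigma(\rho)=\chi D(\rho)=\inf_{F\text{ local}}\frac12\int
c\Big(\zeta_0+\nabla_0\sum_y\tau_yF\Big)^2d\nu_\rho .
\end{equation}
The function $D$ is positive and belongs to $C^\infty([0,1])$ \cite{B}. Let
$\Phi$ be a primitive of $D$.

The environment $(\eta^n_t)$ is the chain generated by $n^2L$ on
$\Omega_n=\{0,1\}^{\bb Z/n\bb Z}$. Fix $T>0$ and a smooth $u_0:\bb T\to(0,1)$,
where $\bb T=\bb R/\bb Z$. Let $u$ be the smooth, $(0,1)$-valued solution of
$\partial_tu=\partial_x^2\Phi(u)$ with initial condition $u_0$. Let $\nu_{u_t}$ be
the product measure with densities $u(t,x/n)$, and let
\[
\be_x=\eta_x-u(t,x/n),\qquad X^n_t(G)=n^{-1/2}\sum_xG(x/n)\,\be_x .
\]
We assume that the law $\mu^n_0$ of $\eta^n_0$ satisfies
\begin{equation}\label{init}
H(\mu_0^n|\nu_{u_0})\le Cn^{9/20},\qquad
X^n_0\to X_0\ \text{ in law in }H^{-1}(\bb T).
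\end{equation}
This holds, for example, if $\mu^n_0=\nu_{u_0}$.

Let $r_z\ge0$, for $z$ in a finite subset of $\bb Z$, be local functions. The
walker $x^n_t\in\bb Z$ starts at $0$ and jumps from $x$ to $x+z$ at rate
$n\,\tau_xr_z(\eta^n_t)$. Put
\[
\omega=\sum_zz\,r_z,\qquad v=\wt\omega,\qquad \varsigma^2=\sum_zz^2\,\wt r_z .
\]
Let $\gamma$ solve $\dot\gamma_t=v(u(t,\gamma_t))$ with $\gamma_0=0$, and set
$Y^n_t=(x^n_t-n\gamma_t)/\sqrt n$.

We now define the limits. Let $\dot{\mathcal W}$ be a space-time white noise and
$B$ a standard Brownian motion, with $X_0$, $\dot{\mathcal W}$, $B$ independent.
Let $\sP_{s,t}$ be the evolution operators of the backward equation
$(\partial_s+D(u)\partial_x^2)G=0$, with kernel $p(s,x;t,y)$. Define
\[
\cM_t(G)=\int_0^t\!\!\int_{\bb T}\sqrt{2\sigma(u)}\,\partial_xG_s\,d\mathcal W,
\qquad X_t(G)=X_0(\sP_{0,t}G)+\cM_t(\sP_{\cdot,t}G).
\]
Thus $X$ solves
$\partial_tX=\partial_x^2(D(u)X)+\partial_x(\sqrt{2\sigma(u)}\,\dot{\mathcal W})$,
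up to the sign of the noise. For smooth $\phi:[0,T]\to\bb R$, set
\begin{equation}\label{Z}
G^t_s=\int_s^t\phi(r)\,p(s,\cdot\,;r,\gamma_r)\,dr,\qquad
Z_t(\phi)=X_0(G^t_0)+\cM_t(G^t).
\end{equation}
This is the meaning of $\int_0^t\phi(s)X_s(\gamma_s)\,ds$. We will see that
$G_s^t\in H^1(\bb T)$ and that $Z(\phi)$ has a continuous version. For a local
function $g$, let $\phi_g(t)=\wt g\,'(u(t,\gamma_t))$. Let
$\alpha_t=\phi_\omega(t)\,\partial_xu(t,\gamma_t)$.

\begin{theorem}\label{main}
Assume \eqref{init}. For any smooth $G_1,\dots,G_k$, the process
$(Y^n,X^n(G_1),\dots,X^n(G_k))$ converges in law, in the $J_1$-Skorohod topology
on $[0,T]$, to $(Y,X(G_1),\dots,X(G_k))$, where
\[
Y_t=\int_0^t\alpha_sY_s\,ds+Z_t(\phi_\omega)+\int_0^t\varsigma(u(s,\gamma_s))\,dB_s .
\]
\end{theorem}

When $u$ is constant, $\alpha$ vanishes and we recover the periodic version of the
theorem of \cite{JM1}.

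\subsection{The additive functional}

For a local function $g$, let
\[
A^n_t(g)=\sqrt n\int_0^t\big\{\tau_{x^n_s}g(\eta^n_s)-\wt g(u(s,x^n_s/n))\big\}\,ds .
\]
Then
\begin{equation}\label{dec}
Y^n_t=\sqrt n\int_0^t\big\{v(u(s,x_s^n/n))-v(u(s,\gamma_s))\big\}\,ds
+A^n_t(\omega)+N^n_t .
\end{equation}
Here $N^n$ is a martingale, also conditionally on the environment, and
$\<N^n\>_t=\int_0^t\sum_zz^2\tau_{x^n_s}r_z\,ds$. Theorem \ref{main} will follow
from the next result.

\begin{theorem}\label{parts}
Assume \eqref{init}.
\begin{itemize}
\item[i)] For every local $g$, the process $A^n(g)$ converges in law to
$Z(\phi_g)$, jointly with $X^n$.
\item[ii)] The conditional law of $N^n$ given the environment converges in
probability to the law of $\int_0^\cdot\varsigma(u(s,\gamma_s))\,dB_s$.
\item[iii)] The law $\mu^n_t$ of $\eta^n_t$ satisfies
$H(\mu^n_t|\nu_{u_t})\le Cn^{9/20}$ for $t\le T$.
\end{itemize}
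\end{theorem}

Taking $r_z\equiv0$ in i) gives the scaling limit of occupation times out of
equilibrium.

\subsection{Auxiliary results}

Each statement below has one large parameter, say $\ell$. We write $a\preceq b$ if
$a\le C_\epsilon\ell^\epsilon b$ for every $\epsilon>0$. A quantity is
\emph{negligible} if it is $O(\ell^{-A})$ for every $A$. The symbols $\<\cdot\>$
and $\|\cdot\|$ refer to $L^2(\nu_\rho)$, and no constant depends on
$\rho\in(0,1)$. We set $\Lambda_m=\{-m+1,\dots,m\}$ and
$\cE(f)=\sum_x\|\nabla_xf\|^2$. We write $\fl_yf=f|_{\eta_y=1}-f|_{\eta_y=0}$.

For an interval $I$, let $\nu_I$ be the average over all rearrangements of the
particles in $I$. If $g$ is supported in $I$ and $\wt g\equiv0$, then $\nu_Ig=0$.
The spectral gap of simple exclusion \cite{Q} gives the Poincar\'e inequality
\begin{equation}\label{gap}
\nu_I\big((f-\nu_If)^2\big)\le C|I|^2\sum_{x:\,x,x+1\in I}\nu_I\big((\nabla_xf)^2\big).
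\end{equation}

\subsubsection{Homogenization}

The following is the one-dimensional case of \cite[Theorem 1.5]{FGW}, together
with the estimate on the dual quantity from which that theorem is derived.

\begin{proposition}[\cite{FGW}]\label{fgw}
There are $\kappa\in(0,1]$ and $C$ such that, for all $k$ and $\rho$,
\begin{align*}
\inf_\phi\frac1{2k}\sum_{x=1}^k\<c_x(\zeta_x+\nabla_x\phi)^2\>&\le\sigma+Ck^{-4\kappa},\\
\sup_g\frac1{2k}\sum_{x=1}^k\<2D\zeta_x\nabla_xg-c_x(\nabla_xg)^2\>&\le\sigma+Ck^{-4\kappa}.
\end{align*}
The infimum is over functions of $\eta_2,\dots,\eta_k$, and the supremum is over
local functions.
\end{proposition}

Let $P_t=e^{tL}$, let $w=c\,\zeta_0$ be the current, and let
$\dd{f,g}=\sum_x\mathrm{Cov}(f,\tau_xg)$. The semigroup is self-adjoint and
contractive for this semi-inner product. Set
$\Gamma(t)=\int_t^\infty\dd{w,P_sw}\,ds$. The Green--Kubo formula
\cite[Part II, Proposition 2.2]{S} states that
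\begin{equation}\label{GK}
\sigma=\chi\<c\>-\Gamma(0).
\end{equation}

\subsubsection{Locality and ensembles}

The next two lemmas are proved in the Appendix. Let $L^m$ be the sum of the
operators $c_x\nabla_x$ that involve only sites of $\Lambda_m$, and let
$P^m_t=e^{tL^m}$. The other bonds that touch $\Lambda_m$ are called \emph{boundary
bonds}; there are $O(1)$ of them. Let $E_r$ be the conditional expectation given
$\eta|_{\Lambda_r}$, let $\cN=\sum_{r\ge1}r(E_r-E_{r-1})$, and let
$t_m=m^2/\log^4m$.

\begin{lemma}\label{local}
There is a negligible sequence $\epsilon_m$ such that, for $g$ supported in
$\Lambda_{m/4}$, $t\le t_m$ and any boundary bond $x$,
\[
\big\|e^{\cN/\sqrt{t_m}}(P_t-P^m_t)g\big\|+\|\nabla_xP^m_tg\|\le\epsilon_m\|g\| .
\]
\end{lemma}

\begin{lemma}\label{ens}
\emph{(a)} Suppose that $g$ depends on $\ell$ sites of $I$, that
$|I|\ge\ell\log^2\ell$ and that $\|g\|_\infty\le\ell^A$. Then
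$|\nu_Ig|\le C_A(\|\wt g\|_\infty+\ell^{-A})$.

\emph{(b)} Every $\phi\in C^\infty([0,1])$ can be written as $\sum_j\wt g_j$,
where $g_j$ is supported in $\Lambda_{3\cdot4^j}$ and $\|g_j\|_\infty$ is
negligible in $2^j$.
\end{lemma}

In case (b), $\phi^{[r]}$ denotes the sum of the $g_j$ with $3\cdot4^j\le r$. Its
mean differs from $\phi$ negligibly in $C^1([0,1])$.

\section{Decay of the corrected current}\label{s3}

Let $W=w+\tau_1\Phi^{[\infty]}-\Phi^{[\infty]}$ be the current minus the value
predicted by Fick's law. For $g$ with $\wt g\equiv0$, define
\[
\|g\|_*=\sup\Big\{\Big\|\sum_xa_x\tau_xg\Big\|:\sum_xa_x^2\le1\Big\},\qquad
N(g)=\sup_\rho\chi^{-1/2}\|g\|_* .
\]
The semigroup contracts $\|\cdot\|_*$, and
\[
\dd{g,g}^{1/2}\le\|g\|_*\le C\sum_r\sqrt r\,\|(E_r-E_{r-1})g\| .
\]
In particular, the errors in Lemma \ref{local} are negligible in $\|\cdot\|_*$.

\begin{theorem}\label{decay}
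As $t\to\infty$, $N(P_tW)\preceq t^{-1}$ and $\Gamma(t)\preceq\chi t^{-1}$.
\end{theorem}

We will use two elementary inequalities. If $f$ is supported in an interval of
length $m$ and $J$ is finite, then
\begin{equation}\label{flip}
\chi\|\fl_yf\|^2\le Cm\,\cE(f),\qquad
\big\|f-E[f\,|\,\eta|_{J^c}]\big\|^2\le\chi\sum_{y\in J}\|\fl_yf\|^2 .
\end{equation}
For the first, exchange $y$ with a site just outside the interval, using at most
$2m$ adjacent exchanges. The second is the Efron--Stein inequality.

\subsection{Second derivatives}

Let $L^{ex}=\sum_x\nabla_x$ and let $f$ be local. Given $\xi\in\Omega$, insert two
new sites between $\xi_{x-1}$ and $\xi_x$, so that they occupy the positions $x$
and $x+1$. Let $\Xi_x(\xi)$ be the value of $f$ when $01$ is inserted, minus its
value when $10$ is inserted. We also regard $\Xi_x$ as a function of $\eta$ that
does not depend on $\eta_x,\eta_{x+1}$. Then $\nabla_xf=\zeta_x\Xi_x$. In the
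variables $\xi$, put
\[
e_x=\chi\|\Xi_{x+1}-\Xi_x\|^2+\chi\,\cE(\Xi_x).
\]

\begin{lemma}\label{boch}
We have $\sum_xe_x\le C\|L^{ex}f\|^2$. Moreover, let $g$ be supported in an
interval $I$, with $\nu_Ig=\nu_I(g\sum_{x\in I}x\eta_x)=0$. Then
\[
|\<gf\>|\le C|I|^2\|g\|\Big(\sum_{x\in I}e_x\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
Expand $\|L^{ex}f\|^2=\sum_{x,y}\<\nabla_xf\,\nabla_yf\>$. A term with $|x-y|\ge2$
equals $\frac14\|\nabla_y\nabla_xf\|^2=\frac\chi2\|\nabla_y\Xi_x\|^2$. Group the
other terms as
\[
\tfrac12\|\nabla_xf\|^2+\tfrac12\|\nabla_{x+1}f\|^2+2\<\nabla_xf\,\nabla_{x+1}f\>.
\]
Only configurations with a single particle or a single hole in $\{x,x+1,x+2\}$
contribute. If $f_1,f_2,f_3$ are the values of $f$ for its three positions, the
sum over these positions is $(f_1-2f_2+f_3)^2$. So the group equals
$\chi\|\Xi_{x+1}-\Xi_x\|^2$. This controls every term of $e_x$ except the exchange
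of $\xi_{x-1}$ and $\xi_x$. For that one, use
$\|\nabla_{x-1}\Xi_x\|\le\|\nabla_{x-1}\Xi_{x+1}\|+2\|\Xi_{x+1}-\Xi_x\|$.

For the second claim, condition on the number of particles in $I$ and on the
configuration outside $I$. Let $b$ be the average of $\Xi_x(\xi)$ over the bonds
$x$ of $I$ and over $\xi$. The Poincar\'e inequalities in $x$ and in $\xi$ give
$\chi\sum_x\|\Xi_x-b\|^2\le C|I|^2\sum_{x\in I}e_x$. The function
$f-b\sum_{x\in I}x\eta_x$ has gradients $\zeta_x(\Xi_x-b)$. Apply \eqref{gap} to
it and use the orthogonality assumptions.
\end{proof}

\subsection{Two-scale expansion}

\begin{lemma}\label{block}
For each $k$ and $\rho$ there is a mean-zero function $\phi$ of
$\eta_2,\dots,\eta_k$ such that $\|\phi\|^2\le C\chi k^3$,
\begin{equation}\label{prim}
\frac1{2k}\sum_{x=1}^k\<c_x(\zeta_x+\nabla_x\phi)^2\>\le\sigma+C\chi k^{-2\kappa},
\end{equation}
and, for all local $g$,
\begin{equation}\label{flux}
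\Big|\sum_{x=1}^k\big\<\{c_x(\zeta_x+\nabla_x\phi)-D\zeta_x\}\nabla_xg\big\>\Big|
\le Ck^{-\kappa}\Big(\chi k\sum_{x=1}^k\|\nabla_xg\|^2\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
If $\chi\ge k^{-2\kappa}$, take the minimizer in Proposition \ref{fgw}. Then
\eqref{prim} holds, and \eqref{flip} bounds $\|\phi\|$. Since
$\sum_{x=1}^k\<\zeta_x\nabla_x\phi\>=-2\<(\eta_1-\eta_{k+1})\phi\>=0$, the function
$\sum_{x=1}^{k+1}x\eta_x+\phi$ comes within $C\chi k^{-2\kappa}$ of the supremum in
Proposition \ref{fgw}. Adding multiples of $g$ to it gives \eqref{flux}.

If $\chi<k^{-2\kappa}$, take $\phi=0$. Since $\<\zeta_0\nabla_0\sum_y\tau_yF\>=0$,
formula \eqref{sigma} gives $0\le\<c\>-D\le C\,\mathrm{Var}(c)\le C\chi$. Hence
$\|(c-D)\zeta_0\|^2\le C\chi^2$, and both bounds follow.
\end{proof}

\begin{lemma}\label{two}
Let $f$ be supported in an interval of length $m\ge k$. There is a local function
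$\hat f$ such that $\|\hat f-f\|\le Ck\sqrt{m\,\cE(f)}$ and, for all local $g$,
\[
\big|\<g\,(L\hat f-DL^{ex}f)\>\big|\le
C\big(k^{-\kappa}\cE(f)^{1/2}+k\sqrt m\,\|L^{ex}f\|\big)\,\cE(g)^{1/2}.
\]
\end{lemma}

\begin{proof}
Split the bonds into blocks $I$ of $k$ consecutive bonds, with translates
$\phi_I$ of $\phi$. Let $I^+$ be the smallest interval that contains the supports
of $c_x$ and $\zeta_x$ for all $x\in I$. Define
\[
b_I=\frac1k\sum_{x\in I}E\big[\Xi_x\,\big|\,\eta|_{(I^+)^c}\big],\qquad
\hat f=f+\sum_Ib_I\phi_I .
\]
At most $Cm$ of the $b_I$ are non-zero, and $\chi k\sum_I\|b_I\|^2\le\cE(f)$.
Since $b_I$ and $\phi_I$ are independent, the first bound follows. For $x\in I$,
\begin{align*}
c_x\nabla_x\hat f-D\nabla_xf={}&b_I\{c_x(\zeta_x+\nabla_x\phi_I)-D\zeta_x\}\\
&+(c_x-D)\zeta_x(\Xi_x-b_I)+c_x\sum_{J\ne I}\phi_J\nabla_xb_J .
\end{align*}
We must test this against $\nabla_xg$ and sum over $x$. For the first term, apply
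\eqref{flux} conditionally on $\eta|_{(I^+)^c}$. This gives
$Ck^{-\kappa}\cE(f)^{1/2}\cE(g)^{1/2}$.

For the second term, \eqref{flip} shows that integrating out $I^+$ changes
$\sqrt\chi\,\Xi_x$ by at most $C(kme_x)^{1/2}$ in norm. Comparing different
$x\in I$ then gives $\chi\sum_{x\in I}\|\Xi_x-b_I\|^2\le Ckm\sum_{x\in I}e_x$.

In the third term, $\nabla_xb_J$ is independent of $\phi_J$. The bonds $x$ that do
not touch $J^+$ satisfy $\chi\sum_x\|\nabla_xb_J\|^2\le k^{-1}\sum_{z\in J}e_z$,
and the Cauchy--Schwarz inequality over $J$ costs a factor $Cm$. The two bonds that
leave $J^+$ satisfy $\chi\|\nabla_xb_J\|^2\le Cmk^{-1}\sum_{z\in J}e_z$ by
\eqref{flip}, and each bond plays this role for at most two blocks. So the squared
norms of the third term add up to at most $Ck^2m\sum_ze_z$. Lemma \ref{boch}
finishes the proof.
\end{proof}

\subsection{Iteration over scales}

Let $\vartheta=\kappa/10$ and
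$\mathfrak m(g)=\sup_\rho|\sum_xx\<\fl_xg\>|$.

\begin{lemma}\label{step}
Let $g$ be supported in $\Lambda_\ell$, with $\wt g\equiv0$ and
$\|g\|_\infty\le C$. For $s=\ell^{2+2\vartheta}$, up to a negligible term,
\[
N(P_sg)\preceq\ell^{-2\vartheta}N(g)+s^{-1/2}\mathfrak m(g).
\]
\end{lemma}

\begin{proof}
We omit terms that are $\sqrt\chi$ times a negligible quantity. By Lemma
\ref{local}, $P_sg$ may be replaced by a mean-zero function whose range is
$\preceq\sqrt s$. Translates with disjoint supports are orthogonal. It is therefore
enough to bound $\|P_sG\|$ for $G=\sum_xa_x\tau_xg$, where $\sum a_x^2\le1$ and $a$
is supported in an interval of length $\preceq\sqrt s$.

Split $\bb Z$ into intervals $J$ of length $\ell$, and let
$G_J=\sum_{x\in J}a_x\tau_xg$. Let $I=I_J$ be an interval of length
$M=\lceil\ell\log^3\ell\rceil$ that contains the support of $G_J$. Let $\bar x$ be
its center, $K$ its number of particles, and $U=\sum_{x\in I}(x-\bar x)\eta_x$.
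Write $G_J=G_J^\perp+\beta_J(K)U$, with $\nu_I(G_J^\perp U)=0$.

Since $\wt g\equiv0$, we have $\<G_JU\>=\chi(\sum_{x\in J}a_x)\sum_xx\<\fl_xg\>$
for every $\rho$. Compare the coefficients of $\rho^K(1-\rho)^{M-K}$, and use
$\nu_I(U^2)=\frac{K(M-K)}{M(M-1)}\sum_{x\in I}(x-\bar x)^2$. This shows that
$\beta_J(K)$ equals $\sum_{x\in J}a_x/\sum_{x\in I}(x-\bar x)^2$ times the mean of
$\sum_xx\,\fl_xg$ when $K-1$ particles are placed uniformly on $M-2$ sites. By
Lemma \ref{ens},
\[
\|\beta_JU\|^2\preceq\chi\,\ell^{-2}\,\mathfrak m(g)^2\sum_{x\in J}a_x^2 .
\]
By \eqref{gap}, $G^\parallel=\sum_J\beta_JU$ satisfies
$|\<G^\parallel f\>|\preceq\sqrt\chi\,\mathfrak m(g)\,\cE(f)^{1/2}$ for all $f$.
Since $\cE(P_sf)\le C\|f\|^2/s$, we get
$\|P_sG^\parallel\|\preceq\sqrt{\chi/s}\,\mathfrak m(g)$.

Now let $G^\perp=\sum_JG_J^\perp$. We have $\sum_J\|G_J^\perp\|^2\le\|g\|_*^2$, so
$\|G^\perp\|\preceq\|g\|_*$. Lemma \ref{boch} gives
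$|\<G^\perp f\>|\preceq\ell^2\|g\|_*\|L^{ex}f\|$ for all $f$. Let $P^{ex}$ be the
semigroup of $L^{ex}$ and take $f=\int_0^sP^{ex}_rG^\perp\,dr$. By duality,
\[
\|P_s^{ex}G^\perp\|\preceq\ell^{-2\vartheta}\|g\|_*,\qquad
\|f\|\preceq\ell^2\|g\|_*,\qquad\|L^{ex}f\|\preceq\|g\|_* ,
\]
and so $\cE(f)^{1/2}\preceq\ell\|g\|_*$. By Lemma \ref{local} with $c\equiv1$, we
may treat $f$ as supported in an interval of length $m\preceq\ell^{1+\vartheta}$.
Apply Lemma \ref{two} with $k=\lceil\ell^{1/10}\rceil$. Then
$\|\hat f\|\preceq\ell^2\|g\|_*$, and $e=L\hat f-DL^{ex}f$ satisfies
$|\<ef'\>|\preceq\ell^{1-\vartheta}\|g\|_*\,\cE(f')^{1/2}$ for all $f'$. Finally,
\[
G^\perp=P_s^{ex}G^\perp-D^{-1}L\hat f+D^{-1}e .
\]
Since $\|P_sL\|\le1/s$, the image under $P_s$ of each of the three terms has norm
$\preceq\ell^{-2\vartheta}\|g\|_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{decay}]
Let $a$ be the supremum of the exponents for which $N(P_tW)=O(t^{-a})$. Define $b$
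in the same way for $\sup_\rho\Gamma(t)/\chi$. Since
$\dd{w,P_tw}=\dd{P_{t/2}W,P_{t/2}W}$, we have $b\ge2a-1$ whenever $a>1/2$. So it is
enough to prove that $a\ge1$.

We first show that $b>0$. Take $F=\phi/k$, with $\phi$ from Lemma \ref{block}. By
Jensen's inequality and \eqref{prim}, the functional in \eqref{sigma} is at most
$\sigma+C\chi k^{-2\kappa}$ at $F$. That functional equals
$\chi\<c\>-2\dd{w,F}-\dd{F,LF}$, and $\dd{F,F}\le C\chi k^2$. The variational
formula for the resolvent and \eqref{GK} give
\[
\int_0^\infty(1-e^{-s/t})\dd{w,P_sw}\,ds\le C\chi\,(k^{-2\kappa}+k^2/t).
\]
Choosing $k=\lceil t^{1/4}\rceil$ shows that $b>0$.

Next, $\sum_xx\,\mathrm{Cov}(P_tw,\eta_x)$ equals $-\chi\<c\>$ at $t=0$, and its
derivative is $\dd{w,P_tw}$. For local $h$, conservation of particles gives
$\sum_xx\,\mathrm{Cov}(P_t(\tau_1h-h),\eta_x)=\chi\wt h'$. Given $t$, let $\ell$ be
the least large integer with $t_\ell\ge t$, and let
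\[
g=P_t^\ell\big(w+\tau_1\Phi^{[\ell/8]}-\Phi^{[\ell/8]}\big).
\]
By Lemma \ref{local}, $N(g-P_tW)$ is negligible. By the two identities and
\eqref{GK}, $\mathfrak m(g)=\sup_\rho\Gamma(t)/\chi$ up to a negligible term.
Lemma \ref{step} and the monotonicity of $N(P_tW)$ now give
\[
(1+\vartheta)a\ge\min\big\{a+\vartheta,\ \tfrac{1+\vartheta}2+b\big\}.
\]
Suppose that $a<1$. Then the second alternative holds, so
$a-\frac12\ge b/(1+\vartheta)>0$. This contradicts $b\ge2a-1$.
\end{proof}

\section{Replacement lemma and entropy bound}\label{s4}

\subsection{The corrector}

Let $S=\frac12\sum_{x\in\Lambda_m}\mathrm{sgn}(x-\frac12)\,\eta_x$, so that
$L^mS=w$. Truncate $S$ at $\pm\sqrt m\log m$, apply $P^m_{t_m}$, and call the
result $\hat S$. Define
\begin{gather*}
F=\hat S-S,\qquad h=P^m_{t_m}\Phi^{[m/4]},\qquad R=w+LF+\tau_1h-h,\\
q_x=\nabla_xF+\mathbf 1_{x=0}\,\zeta_0,\qquad A=\sum_y\tau_yq_{-y},\qquad
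\hat A=\sum_y\tau_y|q_{-y}|,\qquad Q=cA^2 .
\end{gather*}
None of these functions depends on $\rho$, and $\wt R\equiv0$.

\begin{lemma}\label{corr}
We have $\|F\|_\infty\le Cm$, $\|h\|_\infty\le C$,
$\|\hat S\|_\infty+\|R\|_\infty\preceq m^{1/2}$ and
$\|\hat A\|_\infty\preceq m^{3/2}$. Moreover,
\[
\|\hat A\|\preceq1,\qquad\|R\|_*\preceq m^{-2},\qquad
|\wt Q-2\sigma|\preceq m^{-2},\qquad\|Q\|\preceq m^{9/10}.
\]
\end{lemma}

\begin{proof}
On the bonds of $L^m$ we have $q_x=\nabla_x\hat S$. On boundary bonds
$q_x=\nabla_x\hat S+O(1)$. Also $w+LF=\sum_xc_xq_x$ and $|L^m\hat S|\le C$. The
uniform bounds follow.

By Hoeffding's inequality, $\|F-\int_0^{t_m}P^m_tw\,dt\|$ is negligible. Lemma
\ref{local} then shows that $q_x$ is negligible in $L^2$ on boundary bonds, and
that $\|R-P_{t_m}W\|_*$ is negligible. Theorem \ref{decay} bounds $\|R\|_*$. The
spectral theorem gives $\sum_x\|q_x\|^2\preceq\|S\|^2/t_m\preceq m^{-1}$, which
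bounds $\|\hat A\|$.

Up to negligible errors, we may replace $F$ by $\int_0^{t_m}P_tw\,dt$ in
$\frac12\wt Q=\chi\<c\>-2\dd{w,F}-\dd{F,LF}$. The spectral theorem and \eqref{GK}
give $\frac12\wt Q=\sigma+\Gamma(2t_m)$. Let $A'$ be the function $A$ built at the
scale $k=\lceil m^{3/5}\rceil$. The same computation gives
$\|A-A'\|^2\le C\,\Gamma(2t_k)\preceq k^{-2}$, up to a negligible term. Using the
uniform bounds, $\<A^4\>\preceq k^3+m^3k^{-2}\preceq m^{9/5}$.
\end{proof}

From now on $m=\lfloor n^{7/25}\rfloor$, and we work on $\Omega_n$. The relevant
orders of magnitude are
\[
n/m^2\approx n^{0.44},\qquad m^{3/2}\approx n^{0.42},\qquad m^{7/2}\approx n^{0.98}.
\]
For $G:\bb T\to\bb R$ write $G_x=G(x/n)$, $\nabla^nG_x=n(G_{x+1}-G_x)$ and
$\Delta^nG_x=n(\nabla^nG_x-\nabla^nG_{x-1})$. The corrected linear statistic
\[
\cU(G)=\sum_xG_x\eta_x+\frac1n\sum_x\nabla^nG_x\,\tau_xF
\]
satisfies
\begin{align}
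n\nabla_x\cU(G)&=\sum_y\nabla^nG_y\,\tau_yq_{x-y},\label{gradU}\\
n^2L\cU(G)&=n\sum_x\nabla^nG_x\,\tau_xR+\sum_x\Delta^nG_x\,\tau_xh .\label{LU}
\end{align}

Fix $t\le T$, and let $\lambda=\log\frac u{1-u}$. Let $\nu$ be the uniform measure
on $\Omega_n$. Our reference density is
\[
\psi=\frac{d\nu_{u_t}}{d\nu}\,e^\Theta,\qquad
\Theta=\frac1n\sum_x\nabla^n\lambda_x\,\tau_xF .
\]
Then $|\Theta|\le Cm$, and $\psi$ is proportional to $e^{\cU(\lambda)}$. Put
$a_x=\nabla_x\log\psi$. By \eqref{gradU},
\begin{equation}\label{ax}
|na_x|\le C\tau_x\hat A,\qquad
|na_x-\lambda'_x\,\tau_xA|\le C\tfrac mn\,\tau_x\hat A .
\end{equation}
For a probability measure $\mu=f\psi\nu$, write
\[
H=H(\mu|\nu_{u_t}),\qquad\cD=n^2\sum_x\int(\nabla_x\sqrt f)^2\,\psi\,d\nu .
\]
A quantity that depends on $n$, $t$ and $\mu$ is \emph{small} if, for every
$\delta>0$, it is bounded in absolute value by
\[
\delta\cD+C_\delta(H+n^{9/20})
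\]
for all large $n$, all $t\le T$ and all $\mu$. A function $V$ is small if $\mu(V)$
is small. In what follows the constants are also uniform in sites, weights and
test functions.

Let $U$ be a sum of at most $\ell$ bounded functions, attached to distinct bonds
and depending only on their endpoints. If $|\nu_{u_t}(U)|\le C$, then the entropy
inequality and Hoeffding's inequality give
\begin{equation}\label{subg}
\mu(U^2)\le C\ell\,(H+1).
\end{equation}

\subsection{One-block estimates}

Let $I_x$ be an interval of length $M\approx m\log^3m$ centered at $x$. For weights
$b=(b_x)$, let $|b|_p$ be their $\ell^p$ norm.

\begin{lemma}\label{one}
The following functions are small.
\begin{itemize}
\item[(a)] $\sum_xb_x\tau_x(1+\hat A^2)$, if $|b|_\infty\le C$ and
$|b|_1\le n^{0.44}$.
\item[(b)] $\sum_xb_x\tau_x(h-\Phi^{[m]})$, if $|b|_\infty\le n^{0.48}$ and
$|b|_1\le Cn$.
\item[(c)] $\sum_xb_x\tau_x(Q-2\sigma^{[m]})$, if $|b|_\infty\le C$.
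\item[(d)] $\Psi\sum_xb_x\tau_x(\zeta_0A-\zeta_0^2)$, if $|b|_\infty\le C$,
$|\Psi|\le C$, and $\Psi$ is invariant under exchanges in $I_x$ whenever $b_x\ne0$.
\item[(e)] $n\sum_xb_x\tau_xR$, if $|b|_\infty\le C$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $I=I_x$. Let $\pi_I$ be the conditional expectation under $\psi\nu$, given the
number of particles in $I$ and the configuration outside $I$. Then
$\pi_Ig=\nu_I(ge^Y)/\nu_I(e^Y)$, with $Y=\cU(\lambda)-\nu_I\cU(\lambda)$.

Since $F=\hat S-S$, on each atom $Y$ is the sum of two terms. One is a centered
linear function with coefficients $O(M/n)$. The other is
$\preceq m^{3/2}/n$. Therefore $|Y|\le CM^2/n\le1$. By Hoeffding's inequality for
sampling without replacement, $|Y|\preceq m^{3/2}/n$ outside a set of negligible
$\nu_I$-probability.

In particular $\pi_I$ and $\nu_I$ are comparable. Let
$\varepsilon_x=\int(\sqrt f-\pi_I\sqrt f)^2\psi\,d\nu$. By \eqref{gap},
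$\sum_x\varepsilon_x\preceq m^3n^{-2}\cD$. Expanding $f$ around $(\pi_I\sqrt f)^2$
gives, for any $g$,
\begin{equation}\label{box}
|\mu(g-\pi_Ig)|\le2\|\pi_I(g^2)\|_\infty^{1/2}\varepsilon_x^{1/2}
+2\|g\|_\infty\varepsilon_x .
\end{equation}
Throughout, Lemma \ref{ens} converts bounds that hold under every $\nu_\rho$ into
bounds under $\nu_I$.

For $g\ge0$, \eqref{box} implies
$\mu(g)\le2\|\pi_Ig\|_\infty+3\|g\|_\infty\varepsilon_x$. So the mean of the
function in (a) is $\preceq|b|_1+m^6n^{-2}\cD$, which is small.

In (b), (c) and (d), the local function $g$ satisfies $|\wt g|\preceq m^{-2}$ and
$\<|g|\>\preceq1$. Hence $|\pi_I\tau_xg|\preceq m^{-2}+m^{3/2}/n\preceq m^{-2}$. In
(d), the factor $\Psi$ commutes with $\pi_I$. By \eqref{box}, the mean of the sum is
\[
\preceq|b|_1m^{-2}+|b|_2\sup_\rho\|g\|\,\frac{m^{3/2}}n\sqrt\cD
+|b|_\infty\|g\|_\infty\frac{m^3}{n^2}\,\cD .
\]
By Lemma \ref{corr}, this is $\preceq n^{0.44}+n^{0.18}\sqrt\cD+n^{-0.3}\cD$ in all
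three cases.

For (e), write the sum as $\sum_xg_x$ with
$g_x=\frac nm\sum_{y=x}^{x+m-1}b_y\tau_yR$. Then $\|g_x\|\preceq nm^{-5/2}$ and
$\|g_x\|_\infty\preceq nm^{1/2}$. By \eqref{box},
\[
\sum_x|\mu(g_x-\pi_{I_x}g_x)|\preceq\frac{\sqrt n}m\sqrt\cD+\frac{m^{7/2}}n\,\cD ,
\]
which is small. Since $\nu_Ig_x=0$,
\[
|\pi_Ig_x|\le C|\nu_I(g_xY)|+C\nu_I(|g_x|Y^2),
\]
and the last term is $\preceq m^{1/2}/n$.

The function $\tau_yR$ is orthogonal under $\nu_I$ to every function that is
invariant under exchanges in $y+\Lambda_{2m}$. So in $\nu_I(\tau_yR\;Y)$ we may keep
only the terms of $\cU(\lambda)$ indexed within distance $5m$ of $y$. Linearizing
$\lambda$ in them gives
\[
\nu_I(\tau_yR\;Y)=\frac{\lambda'_y}n\,\nu_I\big(\tau_y(RU)\big)
+O\Big(\frac{m^3}{n^2}\,\nu_I|\tau_yR|\Big),\quad
U=\sum_{|z|\le5m}(z\eta_z+\tau_zF).
\]
Under $\nu_\rho$, reversibility and translation invariance give
\[
\<(w+LF)U\>=-\tfrac12\sum_z\<c_zq_z\,\tau_zA\>=-\tfrac12\wt Q,\qquad
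\<(\tau_1h-h)U\>=\chi\wt h' .
\]
Hence $|\<RU\>|\preceq m^{-2}$ for every $\rho$, by Lemma \ref{corr}. We conclude
that $\sum_x|\pi_{I_x}g_x|\preceq n/m^2+m$, which is small.
\end{proof}

\subsection{Replacement at a single site}

The next lemma shows that, for linear functions, $\psi\nu$ can be integrated by
parts as if it were the product measure.

\begin{lemma}\label{ibp}
Let $\theta$ be supported in an interval of length $\ell\le n$, with
$|\theta|_\infty\le C$. Let $|\Psi|\le C$, and suppose that $\nabla_x\Psi=0$ outside
a union of six intervals of length $3m$. Then, up to a small quantity,
\[
n\Big|\mu\Big(\Psi\sum_x\theta_x(\be_x-\be_{x+1})\Big)\Big|\le
C\sqrt{\ell\,\mu(\Psi^2)(\cD+H+1)}+Cn\sum_x|\theta_x|\,\|\nabla_x\Psi\|_\infty .
\]
\end{lemma}

\begin{proof}
We have $\mu(\Psi\zeta_x)=-\frac12\int\zeta_x\nabla_x(\Psi f\psi)\,d\nu$, and
\[
\nabla_x(\Psi f\psi)=\nabla_x\Psi\cdot(f\psi)(\eta^{x,x+1})
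+\Psi\psi e^{a_x}\nabla_xf+\Psi f\psi\,(e^{a_x}-1).
\]
Multiply by $n\theta_x$ and sum over $x$. The first term gives the last term in the
statement. Since $|\nabla_xf|\le2\sqrt f\,|\nabla_x\sqrt f|+(\nabla_x\sqrt f)^2$, the
second gives at most $C\sqrt{\ell\mu(\Psi^2)\cD}+C\cD/n$. It remains to bound the
mean of
\[
\Psi\sum_x\theta_x\big\{\tfrac n2\zeta_x(e^{a_x}-1)-\nabla^nu_x\big\}.
\]
By \eqref{ax} and Lemma \ref{one}(a), we may replace $n(e^{a_x}-1)$ by
$\lambda'_x\tau_xA$. We may then replace $\zeta_x\tau_xA$ by $\zeta_x^2$. For this
we use Lemma \ref{one}(d) at the sites $x$ for which $\Psi$ is invariant in $I_x$,
and Lemma \ref{one}(a) at the other $O(M)$ sites. Since $\lambda'\chi(u)=u'$, the
sum $\sum_x\theta_x(\frac12\lambda'_x\zeta_x^2-\nabla^nu_x)$ has mean $O(1)$ under
$\nu_{u_t}$. Apply \eqref{subg} and the Cauchy--Schwarz inequality.
\end{proof}

Write $\be^J$ for the average of $\be_x$ over an interval $J$.

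\begin{lemma}\label{sob}
If $|J|=r\le n^{2/3}$, then $n\mu((\be^J)^2)\le Cn/r$, up to a small quantity.
\end{lemma}

\begin{proof}
Fix $\epsilon>0$, and let $J'\supset J$ have length $\lceil\epsilon n\rceil$. Then
$\Psi=\be^J-\be^{J'}$ equals $\sum_x\theta_x(\be_x-\be_{x+1})$, with $\theta$
supported in $J'$ and $|\theta|_\infty\le1$. The gradient $\nabla_x\Psi$ vanishes
except on four bonds, where it is at most $2/r$. Lemma \ref{ibp} and Young's
inequality give
\[
n\mu(\Psi^2)\le C\epsilon(\cD+H+1)+Cn/r,
\]
up to a small quantity. By \eqref{subg},
$n\mu((\be^{J'})^2)\le C\epsilon^{-1}(H+1)$. Since $\epsilon$ is arbitrary, the
lemma follows.
\end{proof}

\begin{theorem}[Replacement lemma]\label{single}
Let $g$ be supported in $\Lambda_k$, with $k\le m$ and $\|g\|_\infty\le1$. For every
site $x$, the function
\[
k^{-3}\,n\,\big\{\tau_xg-\wt g(u_x)-\wt g\,'(u_x)\,\be_x\big\}
\]
is small. Consequently, for $\phi\in C^\infty([0,1])$, so is
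$n\{\tau_x\phi^{[m]}-\phi(u_x)-\phi'(u_x)\be_x\}$.
\end{theorem}

\begin{proof}
Take $x=0$. Decompose $g$ into martingale differences under $\nu_{u_t}$, from left
to right. Decompose each coefficient again, from right to left. This gives
\[
g=\nu_{u_t}(g)+\sum_i\nu_{u_t}(\fl_ig)\,\be_i+\sum_{j<i}\be_j\,g_{ij}\,\be_i ,
\]
where $|g_{ij}|\le4$ and $g_{ij}$ depends only on the sites strictly between $j$
and $i$. The constant term is $\wt g(u_0)+O(k^2/n)$. The linear coefficients are
bounded and add up to $\wt g\,'(u_0)+O(k^3/n)$. By Lemma \ref{ibp} with $\Psi=1$,
$n(\be_i-\be_0)$ is small. It remains to show that $n\be_jg_{ij}\be_i$ is small.

Let $r=\lceil n^{0.3}\rceil$ and $\ell=\lceil n^{0.6}\rceil$. We make three
replacements:
\begin{enumerate}
\item $\be_i$ by its average over $[i,i+r)$;
\item $\be_j$ by its average over $(j-\ell,j]$;
\item the average over $[i,i+r)$ by the average over $[i,i+\ell)$.
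\end{enumerate}
Each is an application of Lemma \ref{ibp}, with $\Psi$ the product of the other two
factors. In each case $\nabla_y\Psi=0$ wherever $\theta_y\ne0$.

The first replacement costs $C\sqrt{r(\cD+H+1)}$, which is small. In the other two,
$\Psi$ contains an average over at least $r$ sites. By Lemma \ref{sob},
\[
\ell\,\mu(\Psi^2)\le Cn^{0.3}+Cn^{-0.4}(\cD+H+n^{9/20}),
\]
so these costs are small too. We are left with $n$ times a bounded function times
two averages over $\ell$ sites. This is small by Lemma \ref{sob}, because
$n/\ell\le n^{0.4}$.

The last assertion follows by summing over the terms of Lemma \ref{ens}(b).
\end{proof}

\begin{proposition}\label{stat}
Suppose that $\|G''\|_{L^1}\le1$ and $\|G'''\|_{L^1}\le n^{0.48}$. Then the
following functions are small:
\begin{gather*}
n^2L\cU(G)-\sum_x\Delta^nG_x\,\{\Phi(u_x)+D(u_x)\be_x\},\\
n^2\sum_xc_x(\nabla_x\cU(G))^2-2\sum_x(\nabla^nG_x)^2\{\sigma(u_x)+\sigma'(u_x)\be_x\}.
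\end{gather*}
The entropy production $\Pi=\psi^{-1}(n^2L-\partial_t)\psi$ is also small.
\end{proposition}

\begin{proof}
We have $|\nabla^nG|_\infty\le1$, $|\Delta^nG|_1\le Cn$ and
$|\Delta^nG|_\infty\le n^{0.48}$. For the first function, combine \eqref{LU}, Lemma
\ref{one}(b),(e) and Theorem \ref{single}.

Let $o_x$ be the oscillation of $\nabla^nG$ within distance $m+1$ of $x$. Then
$|o|_1\le Cm$. By \eqref{gradU}, $n^2c_x(\nabla_x\cU(G))^2$ differs from
$(\nabla^nG_x)^2\tau_xQ$ by at most $Co_x\tau_x\hat A^2$. Lemma \ref{one}(a),(c) and
Theorem \ref{single} handle the second function.

Finally, $L\psi/\psi=\sum_xc_x(e^{a_x}-1)$. After multiplication by $n^2$, the
remainder of order three is $\preceq m^{3/2}n^{-1}\sum_x\tau_x\hat A^2$, which is
small. Also $\partial_t\log\psi=\sum_x\partial_t\lambda_x\,\be_x+O(m)$. Apply the
first two claims to a multiple of $\lambda$. Up to a small function, $\Pi$ equals
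\[
\sum_x\big\{\lambda''\Phi(u)+(\lambda')^2\sigma(u)\big\}_x
+\sum_x\big\{\lambda''D(u)+(\lambda')^2\sigma'(u)-\partial_t\lambda\big\}_x\,\be_x .
\]
The first sum is $O(1)$, since its summand is the derivative of $\lambda'\Phi(u)$.
The coefficients of the second vanish, since
$\chi(u)\,\partial_t\lambda=(\sigma(u)\lambda')'$.
\end{proof}

\subsection{Entropy bound}

We now bring in the walker. Call $V_t(\eta,x)$ small if $V_t(\cdot,x)$ is small,
uniformly in $x\in\bb Z/n\bb Z$.

\begin{theorem}\label{ent}
Assume \eqref{init}. Then $H(\mu^n_t|\nu_{u_t})\le Cn^{9/20}$ for $t\le T$. Let
$(V^i)$ be a family of polynomially many functions that are uniformly small and
polynomially bounded. Then
\[
\bb E\Big[\max_i\sup_{t\le T}\Big|\int_0^tV^i_s(\eta^n_s,x^n_s)\,ds\Big|\Big]
\le Cn^{9/20}.
\]
\end{theorem}

\begin{proof}
We use an $L^p$ norm with a varying exponent, as in Gross's argument \cite{G}.
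First let $\eta_0^n$ have law $\nu_{u_0}$, and write $\bb E^0$ for the corresponding
expectation. For small $V$ and $\delta>0$, define $\varphi_t$ by
\[
\varphi_t(\eta,x)\,\psi_t(\eta)\,\nu(\eta)=
\bb E^0\big[e^{\delta\int_0^tV_sds};\ \eta^n_t=\eta,\ x^n_t=x\bmod n\big].
\]
Let $p=1+e^{-Kt}$ and $\mathcal Z_t=\sum_x\int\varphi_t^p\psi_t\,d\nu$. Let $\mu$ be
the probability measure $\varphi_t^p\psi_t\nu/\mathcal Z_t$ on pairs $(\eta,x)$.
Denote by $\cD$ and $H$ the averages of these quantities over the conditional laws
of $\eta$ given $x$.

For $a,b\ge0$ and $1<p\le2$,
\[
p\,a(b^{p-1}-a^{p-1})\le(p-1)\big\{b^p-a^p-(b^{p/2}-a^{p/2})^2\big\}.
\]
This is the weighted arithmetic-geometric mean inequality for $(ab)^{p/2}$ and
$b^p$. Apply it to each transition in the forward equation for $\varphi_t$, and
discard the negative term for the jumps of the walker. We obtain
\[
\frac d{dt}\frac{\log\mathcal Z_t}p\le
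\frac{p-1}p\big\{\mu(\Pi+n\tau_x\varpi)-\epsilon_0\cD\big\}
+\frac{p'}{p^2}\,\mu\Big(\log\frac{\varphi_t^p}{\mathcal Z_t}\Big)+\delta\mu(V),
\]
where $\varpi=\sum_z(\tau_{-z}r_z-r_z)$. Since $\wt\varpi\equiv0$, Theorem
\ref{single} shows that $n\tau_x\varpi$ is small. So is $\Pi$. We apply these bounds
conditionally on $x$. Moreover $p'=-K(p-1)$ and
$\mu(\log(\varphi_t^p/\mathcal Z_t))\ge H-Cm-\log n$.

Choose $K$ large, and then $\delta$ small. The terms in $\cD$ and $H$ are then
non-positive, and the derivative is at most $Cn^{9/20}$. Since
$\log\mathcal Z_0\le Cm$, we get $\log\mathcal Z_t\le Cn^{9/20}$.

Let $q$ be the exponent conjugate to $p$. It is bounded on $[0,T]$. By H\"older's
inequality and $|\Theta|\le Cm$, for any $g\ge0$,
\[
\bb E^0\big[e^{\delta\int_0^tV_sds}\,g(\eta^n_t)\big]\le
e^{Cn^{9/20}}\,\|g\|_{L^q(\nu_{u_t})}.
\]
The relative entropy of the true law of the process with respect to $\bb P^0$ is
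$H(\mu^n_0|\nu_{u_0})$. The entropy inequality, with $V=0$ and
$g=(d\mu^n_t/d\nu_{u_t})^{1/q}$, gives the first claim.

For the second, restrict $t$ to a polynomially fine grid, at a cost $O(1)$. Take
$g=1$. Bound the exponential of the maximum by the sum over $i$, over the grid and
over both signs, and use the entropy inequality again.
\end{proof}

This proves Theorem \ref{parts} iii).

\section{Tightness}\label{s5}

In this section and the next, only the environment appears. Let
$\epsilon_n=n^{-0.48}$. Let $\varphi$ be a smooth probability density supported in
$(-1,1)$, and set
\[
\varphi^n_s(y)=\frac1{\epsilon_n}\varphi\Big(\frac{y-\gamma_s}{\epsilon_n}\Big),
\qquad Z^n_t(\phi)=\int_0^t\phi(s)\,X^n_s(\varphi^n_s)\,ds .
\]
We will see in Section \ref{s7} that $Z^n(\phi_g)$ approximates $A^n(g)$.

Call $G:[0,T]\times\bb T\to\bb R$ \emph{admissible} if it is smooth in space,
continuous and piecewise $C^1$ in time, and
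\[
\sup_s\big\{\|G_s\|_\infty+\|G''_s\|_{L^1}+\epsilon_n\|G'''_s\|_{L^1}\big\}
+\int_0^T\|\partial_sG'_s\|_{L^1}\,ds\le C\log n .
\]
Let $\cM^n(G)$ be the Dynkin martingale of $n^{-1/2}\cU(G_s)$. By \eqref{gradU},
its jumps are $\preceq(m/n)^{3/2}$.

\begin{lemma}\label{dyn}
The difference
\[
X^n_t(G_t)-X^n_0(G_0)-\int_0^tX^n_s\big((\partial_s+D(u)\partial_x^2)G_s\big)\,ds
-\cM^n_t(G)
\]
tends to $0$ in $L^1$, uniformly in $t\le T$ and over any family of at most $n$
admissible functions. For each admissible $G$,
\[
\bb E\Big|\<\cM^n(G)\>_t-\frac2n\int_0^t\sum_x(\nabla^nG_x)^2
\{\sigma(u_x)+\sigma'(u_x)\be_x\}\,ds\Big|\le Cn^{-0.54}.
\]
\end{lemma}

\begin{proof}
Apply Proposition \ref{stat} to $G/(C\log n)$, and then Theorem \ref{ent}. This
gives the second claim. It also replaces $n^2L\cU(G)$ in Dynkin's formula by
$\sum_x\Delta^nG_x\{\Phi(u_x)+D(u_x)\be_x\}$, with an error $O(n^{9/20}\log n)$.

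The other errors are deterministic. The corrector and its time derivative
contribute $O(m\log n)$. Summation by parts gives
$\sum_x\{\Delta^nG_x\Phi(u_x)-G_x\partial_su_x\}=O(\log n)$. Finally,
$\sum_x|\Delta^nG_x-G''_x|\le C\|G'''\|_{L^1}\le Cn^{0.48}\log n$. All these errors
are $o(\sqrt n)$.
\end{proof}

Define $G^{t,n}_s=\int_s^t\phi(r)\,\sP_{s,r}\varphi^n_r\,dr$ for $s\le t$, and
$G^{t,n}_s=0$ for $s\ge t$. On $[0,t]$ it solves
$(\partial_s+D(u)\partial_x^2)G=-\phi\,\varphi^n_s$.

\begin{lemma}\label{test}
The functions $G^{t,n}$ are admissible. They converge in $H^1(\bb T)$ to the
functions $G^t$ of \eqref{Z}, uniformly in $s\le t\le T$. Moreover,
\[
\int_0^T\|G^{t,n}_s-G^{t',n}_s\|_{H^1}^2\,ds\le C|t-t'|^{3/2}.
\]
\end{lemma}

\begin{proof}
The coefficient $D(u)$ is smooth and positive. Hence $\sP_{s,r}$ is bounded on the
Sobolev spaces $W^{j,q}(\bb T)$, and the derivatives of its kernel satisfy Gaussian
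bounds \cite[Chapter 9]{F}. Use the first fact when $r-s\le\epsilon_n^2$ and the
second otherwise. This gives
\[
\|\partial_x^j\sP_{s,r}\partial_x^k\varphi^n_r\|_{L^q}\le
C(\epsilon_n+\sqrt{r-s})^{-j-k-1+1/q}.
\]
Integrating in $r$ bounds $\|G\|_\infty$, $\|G''\|_{L^1}$ and $\|G'''\|_{L^1}$ as
required.

The function $\partial_sG^{t,n}$ solves the backward equation with final value
$-\phi(t)\varphi^n_t$ and source
$\partial_s(\phi\varphi^n_s)+\partial_sD(u)\,G''$. Since
$\partial_s\varphi^n_s=-\dot\gamma_s\,\partial_x\varphi^n_s$, Duhamel's formula
gives $\|\partial_sG'_s\|_{L^1}\le C(t-s)^{-1/2}+C\log n$. This proves
admissibility.

The other two claims follow from
$\|\sP_{s,r}\varphi^n_r\|_{H^1}\le C(r-s)^{-3/4}$, by dominated convergence and by
direct integration.
\end{proof}

\begin{proposition}\label{tight}
The processes $Z^n(\phi)$ and $X^n(G)$, for smooth $\phi$ and $G$, are tight. Their
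limit points are continuous.
\end{proposition}

\begin{proof}
Take a grid in $[0,T]$ with mesh of order $n^{-0.51}$. Since
$|X^n_s(\varphi^n_s)|\le C\sqrt n$, the process $Z^n(\phi)$ is uniformly close to
its linear interpolation on the grid. By Lemma \ref{dyn}, uniformly over grid
points,
\begin{equation}\label{mild}
Z^n_t(\phi)=X^n_0(G^{t,n}_0)+\cM^n_T(G^{t,n})+o(1)
\end{equation}
in probability. The first term is tight, with continuous limits, by \eqref{init}
and Lemma \ref{test}. For distinct grid points $t,t'$, Lemmas \ref{dyn} and
\ref{test} give
\[
\bb E\big[\cM^n_T(G^{t,n}-G^{t',n})^2\big]\le C|t-t'|^{3/2}+Cn^{-0.54}
\le C|t-t'|^{1.05}.
\]
The Kolmogorov--Centsov criterion applies to the interpolated process. This proves
the claim for $Z^n(\phi)$.

The same argument, with the smooth source $D(u)G''$ in place of $\phi\varphi^n$,
applies to $\int_0^tX^n_s(D(u)G'')\,ds$. The martingales $\cM^n(G)$ converge, as
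shown in the next section. Lemma \ref{dyn} then gives the claim for $X^n(G)$.
\end{proof}

\section{Limit points of the additive functional}\label{s6}

We use the martingale central limit theorem \cite[Chapter VIII.3]{JS} in the
following form. Suppose that the jumps of a sequence of martingales tend to zero
uniformly, and that their predictable covariations converge in probability to
deterministic continuous functions. Then they converge to the corresponding
Gaussian martingale.

\begin{proposition}\label{limit}
Any finite family of processes $Z^n(\phi)$ and $X^n(G)$ converges jointly in law to
the corresponding family $Z(\phi)$, $X(G)$.
\end{proposition}

\begin{proof}
Let $G^n$ be admissible, and suppose that $G^n\to G$ in $L^2([0,T];H^1(\bb T))$. By
\eqref{subg} and Theorem \ref{ent}, the term containing $\be_x$ in the quadratic
variation of Lemma \ref{dyn} tends to zero. Hence
\[
\<\cM^n(G^n)\>_t\longrightarrow\int_0^t\!\!\int_{\bb T}2\sigma(u)(\partial_xG_s)^2\,dx\,ds
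\]
in probability. Covariations follow by polarization. So any finite family
$\cM^n(G^n)$ converges to the corresponding family $\cM(G)$.

The hypotheses of the martingale central limit theorem remain true if the law of
$\eta^n_0$ is multiplied by a bounded density. Thus the limiting martingales are
independent of $X_0$. By Lemma \ref{dyn},
\[
X^n_t(G)=X^n_0(\sP_{0,t}G)+\cM^n_t(\sP_{\cdot,t}G)+o(1),
\]
and \eqref{mild} holds at any fixed $t$. Together with Lemma \ref{test}, these
formulas identify the finite-dimensional distributions. Proposition \ref{tight}
finishes the proof.
\end{proof}

\section{Asymptotic independence}\label{s7}

We return to the walker. Let $\ell=n\epsilon_n=n^{0.52}$, and let $\tau$ be the
first time at which $|x^n_t-n\gamma_t|\ge\ell$. The next lemma moves the point of
observation from the walker to the curve $\gamma$.

\begin{lemma}\label{move}
For every local function $g$,
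\[
\bb E\Big[\sup_{t\le T\wedge\tau}\big|A^n_t(g)-Z^n_t(\phi_g)\big|\Big]\le Cn^{-0.015}.
\]
\end{lemma}

\begin{proof}
Fix $t$ and a site $x$ within distance $\ell$ of $n\gamma_t$ on the ring. Let
$U=n^{-1/2}X^n_t(\varphi^n_t)$. This is a weighted average of the variables $\be_y$,
with weights $O(1/\ell)$ and total weight $1+O(1/\ell)$. Write
\begin{align*}
n\{\tau_xg-\wt g(u_x)-\phi_g(t)U\}={}&n\{\tau_xg-\wt g(u_x)-\wt g\,'(u_x)\be_x\}\\
&+n\wt g\,'(u_x)(\be_x-U)+n\{\wt g\,'(u_x)-\phi_g(t)\}U .
\end{align*}
The first term is small by Theorem \ref{single}. By Lemma \ref{ibp} with $\Psi=1$,
the mean of the second is at most $C\sqrt{\ell(\cD+H+1)}+Cn/\ell$, up to a small
quantity. The third is at most $C\ell|U|$, and its mean is at most
$C\sqrt{\ell(H+1)}$ by \eqref{subg}.

Since $\ell=n^{0.07}n^{9/20}$, the left-hand side is $n^{0.035}$ times a small
function. Define it to be zero at all other sites $x$, apply Theorem \ref{ent}, and
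divide by $\sqrt n$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{parts}]
For $t\le T\wedge\tau$, a Taylor expansion shows that the first term of \eqref{dec}
is $\int_0^t\alpha_sY^n_s\,ds+O(n^{-3/2}\ell^2)$. By Lemma \ref{move},
\begin{equation}\label{final}
Y^n_t=\int_0^t\alpha_sY^n_s\,ds+Z^n_t(\phi_\omega)+N^n_t+o(1)
\end{equation}
in probability, uniformly in $t\le T\wedge\tau$. The processes $Z^n(\phi_\omega)$
are tight, and $\<N^n\>_T\le C$. By Gronwall's inequality,
$\sup_{t\le T\wedge\tau}|Y^n_t|$ is tight. But $|Y^n_\tau|\ge n^{0.02}$, so
$\bb P(\tau\le T)\to0$. Lemma \ref{move} and Proposition \ref{limit} now prove
Theorem \ref{parts} i).

Apply i) to $g=\sum_zz^2r_z$. It shows that
$\<N^n\>_t\to\int_0^t\varsigma^2(u(s,\gamma_s))\,ds$ in probability. The jumps of
$N^n$ are $O(n^{-1/2})$, and $N^n$ is a martingale given the environment. Realize
all the processes on one probability space. Every subsequence has a further
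subsequence along which, for almost every environment, the quadratic variations
converge in conditional probability. The martingale central limit theorem gives ii).

The processes $Z^n(\phi_\omega)$ and $X^n$ are functions of the environment alone.
By ii), they are asymptotically independent of $N^n$. The solution of the linear
equation \eqref{final} depends continuously on its forcing term in the uniform
norm. Theorem \ref{main} follows.
\end{proof}

\appendix

\section{Locality and equivalence of ensembles}

\begin{proof}[Proof of Lemma \ref{local}]
This is a form of the cutoff estimate of \cite{JLQY}, which we prove by Davies'
method. Let $\Delta_r=E_r-E_{r-1}$ and $\Delta_0=E_0$. The operator $c_x\nabla_x$ is
bounded and self-adjoint. It commutes with $E_r$ unless $\big||x|-r\big|\le C$. So
for $r\ne r'$, the operator $\Delta_rL^m\Delta_{r'}$ is uniformly bounded, and it
vanishes if $|r-r'|>C$. For $0\le\theta\le1$ it follows that
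\begin{align*}
\<f\,e^{\theta\cN}L^me^{-\theta\cN}f\>
&=\sum_{r,r'}\cosh(\theta(r-r'))\<\Delta_rf\,L^m\Delta_{r'}f\>\\
&\le\<fL^mf\>+C\theta^2\|f\|^2\le C\theta^2\|f\|^2 .
\end{align*}
Hence $\|e^{\theta\cN}P^m_tg\|\le e^{C\theta^2t}\|e^{\theta\cN}g\|$. Letting
$m\to\infty$ gives the same bound for $P_t$.

Take $\theta=t_m^{-1/2}$, so that $\theta m=\log^2m$. The bound with $2\theta$ gives
$\|(1-E_{m-C})P^m_tg\|\le Ce^{-3\theta m/2}\|g\|$. This controls $\nabla_xP^m_tg$
on boundary bonds. Now insert the bound with $\theta$ into
\[
(P_t-P^m_t)g=\int_0^tP_{t-s}(L-L^m)P^m_sg\,ds .
\]
The function $(L-L^m)P^m_sg$ is supported in $\Lambda_{m+C}$. So the weighted norm
is at most $Ct_me^{-\theta m/2}\|g\|$, which is negligible.
\end{proof}

\begin{proof}[Proof of Lemma \ref{ens}]
Let $p(\rho)=\sum_Kp_K\binom MK\rho^K(1-\rho)^{M-K}$ be a polynomial, and let
$\Psi(y)=\max_{a\in\bb R}|p(\sin^2\frac{a+iy}2)|$. We claim that
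\begin{equation}\label{four}
|p_K|\le C\sup_{y\ge0}\Psi(y)\,(\cosh y)^{-M/2}.
\end{equation}
This is clear for $K=0$ and $K=M$. Otherwise take $\rho=K/M$, and put
$z=1-\rho+\rho e^{i\theta}$ and $\rho_\theta=\rho e^{i\theta}/z$. Fourier inversion
gives
\[
p_K\binom MK\rho^K(1-\rho)^{M-K}=
\frac1{2\pi}\int_{-\pi}^\pi z^Mp(\rho_\theta)\,e^{-iK\theta}\,d\theta .
\]
If $\rho_\theta=\sin^2\frac{a+iy}2$, then
$\cosh y=|\rho_\theta|+|1-\rho_\theta|=1/|z|$. Also
$\int|z|^{M/2}d\theta\le C(M\chi)^{-1/2}$. By Stirling's formula, the binomial weight
on the left is at least $c(M\chi)^{-1/2}$. This proves \eqref{four}. Below we use
$\log\cosh y\ge\frac13\min(y,y^2)$.

(a) Take $p=\wt g$ and $M=|I|$. The $p_K$ are the values of $\nu_Ig$. We have
$\Psi(y)\le\ell^A(\cosh y)^\ell$. So the range $y\ge\ell^{-1/2}$ contributes a
negligible amount to \eqref{four}. Let $\epsilon=\|\wt g\|_\infty+\ell^{-A}$, so that
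$\Psi(0)\le\epsilon$. For $y\le\ell^{-1/2}$, the three lines theorem gives
$\Psi(y)\le\epsilon\exp(C_Ay\sqrt\ell\log\ell)$. Since $M\ge\ell\log^2\ell$, the
product of this bound with $e^{-My^2/6}$ is at most $C_A\epsilon$.

(b) By Jackson's theorem, $\phi$ is a sum of polynomials $p^{(j)}$ of degree at most
$2^j$, whose supremum norms on $[0,1]$ are negligible in $2^j$. Bernstein's
inequality gives $\Psi(y)\le\|p^{(j)}\|_\infty e^{2^jy}$. With $M=6\cdot4^j$,
\eqref{four} gives $|p^{(j)}_K|\le C\|p^{(j)}\|_\infty$. Let $g_j=p^{(j)}_K$, where
$K$ is the number of particles in $\Lambda_{3\cdot4^j}$.
\end{proof}

\end{document}
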